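\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HT}{\mathcal{HT}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cone}{\operatorname{Cone}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title{Periodicity and local models of log canonical thresholds}
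\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the log canonical thresholds of a fixed dimension near an accumulation point $c$ of arbitrary order $r$. We show that every nearby threshold is the sum of $c$ and the threshold of an $r$-dimensional pair with controlled coefficients, and that a parabolic M\"obius transformation fixing $c$ sends nearby thresholds to thresholds. For $r=1$, the nearby thresholds are exactly the terms of finitely many series $c+\frac{1}{a+nN}$. For $r=2$, their distances to $c$ are, up to a fixed factor, thresholds of plane curves. This strengthens the theorem of Liu, Meng, and Xie that the set of log canonical thresholds is standardized.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties are defined over $\Cc$. Given $\Gamma\subset\mathbb R$, we write $\partial\Gamma$ for its set of accumulation points and $\partial^k\Gamma$ for the $k$-th iterate. An accumulation point of $\Gamma$ has \emph{order} $r$ if it lies in $\partial^r\Gamma\setminus\partial^{r+1}\Gamma$.

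\medskip

\noindent\textbf{Log canonical thresholds}. This paper is about the values that log canonical thresholds take in a given dimension. It will be convenient to define the threshold of a divisor which need not be effective.

\begin{defn}
Let $(X,B)$ be a log canonical (lc) pair and $D$ a $\Qq$-Cartier $\Qq$-divisor. We set
$$\lct(X,B;D):=\sup\{t\geq 0\mid \text{all log discrepancies of }(X,B+tD)\text{ are non-negative}\}.$$
We let $\lct(d)$ be the set of finite values of $\lct(X,B;D)$ with $\dim X=d$ and $B,D$ effective Weil divisors, and we put $\lct(0):=\{0\}$. We let $\HT_d\subset\lct(d)$ be the subset obtained when $X$ is smooth and $B=0$.
\end{defn}

Hacon, M\textsuperscript{c}Kernan, and Xu \cite{HMX14} proved that $\lct(d)$ satisfies the ascending chain condition (ACC) and that $\partial^r\lct(d)=\lct(d-r)\setminus\{1\}$ for $1\leq r\leq d$. Their description of the accumulation points has been extended to generalized pairs \cite{Liu18} and to bounded coregularity \cite{FMP22}. Liu, Meng, and Xie \cite{LMX24} asked how these points are approached, and proved that $\lct(d)$ is \emph{standardized}. This amounts to the following statement: near an accumulation point $c$ of order one, $\lct(d)$ is contained in a finite union of sets $\{c+\frac bn\mid n\in\Nn^+\}$.

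Their theorem leaves two questions open. It does not say which denominators $n$ occur, and it does not describe $\lct(d)$ near a point of order at least two. Explicit answers exist in low dimension, for instance for $\HT_2$ (see \cite{Kol08}) and for $\HT_3\cap[\frac56,1]$ \cite{Kuw99}. We address both questions in every dimension. The following sets serve as local models.

\begin{defn}\label{defn: L}
For positive integers $r$ and $N$, we let $\LL(r,N)$ be the set of finite values of $\lct(X,B;D)$ such that $\dim X=r$, the divisors $NB$ and $ND$ are integral, and $B+\frac1ND\geq 0$.
\end{defn}

Thus $D$ may have negative coefficients, but only of bounded size and only along $B$. Thresholds of non-effective divisors were studied by Nakamura \cite{Nak16}. We have $\lct(r)\subset\LL(r,N)\subset\LL(r',N')$ if $r\leq r'$ and $N\mid N'$, and
\begin{equation}\label{eq: L1}
\LL(1,N)=\left\{\frac jn\ \middle|\ j\in\{0,1,\dots,N\},\ n\in\Nn^+\right\}.
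\end{equation}

\begin{thm}[\textbf{Main Theorem}]\label{thm: main}
Let $d$ be a positive integer and $c$ an accumulation point of $\lct(d)$ of order $r$. Then there exist a positive integer $N$ and a positive real number $\epsilon$ such that the set
$$\Lambda:=\{\gamma-c\mid\gamma\in\lct(d),\ 0<|\gamma-c|<\epsilon\}$$
has the following properties.
\begin{enumerate}
\item $\lct(r)\cap(0,\epsilon)\subset\Lambda\subset\LL(r,N)$.
\item If $\delta\in\Lambda$, then $\frac{\delta}{1+N\delta}\in\Lambda$. In other words, the set $\{\frac1\delta\mid\delta\in\Lambda\}$ is stable under adding $N$.
\item If $r=1$, then there are positive rational numbers $a_1,\dots,a_m$ such that
$$\Lambda=\left\{\frac{1}{a_i+nN}\ \middle|\ 1\leq i\leq m,\ n=0,1,2,\dots\right\}.$$
\item If $r=2$, then $\HT_2\cap(0,\epsilon)\subset\Lambda\subset N\cdot\HT_2$.
\end{enumerate}
\end{thm}

By \eqref{eq: L1}, the main theorem of \cite{LMX24} is the case $r=1$ of the upper bound in (1). Part (1) extends it to every order, and part (3) replaces its inclusion by an equality. We prove Theorem \ref{thm: main} for more general boundary coefficients; see Theorem \ref{thm: main with boundary}.

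Two examples illustrate the statement.

\begin{ex}\label{ex: plane}
Let $k,n,j_1,j_2$ be positive integers with $j_1,j_2\leq\min\{k,n\}$ and $j_1j_2<kn$. By Howald's formula \cite{How01}, the monomial ideal $(x^{k-j_2}y^k,\ x^{k-j_2+n-j_1}y^{k-j_1})$ has log canonical threshold
\begin{equation}\label{eq: plane}
\gamma=\left(k-\frac{j_1j_2}{n}\right)^{-1}.
\end{equation}
If $\gamma\leq1$, a general element of the ideal shows that $\gamma\in\HT_2$. We have $(\gamma-\frac1k)^{-1}=\frac{k^2n}{j_1j_2}-k$, and replacing $n$ by $n+j_1j_2$ increases this number by $k^2$. This is the periodicity in Theorem \ref{thm: main}(2).
\end{ex}

\begin{ex}
The point $\frac13$ has order two in $\lct(3)$. For $m,n\gg0$, the polynomial $x^3y+x^2z^m+y^n$ has threshold $\frac13+\delta$ at the origin, where
$$\delta=\frac{2}{3n}+\frac{1}{3m}+\frac{2}{3mn}=\lct\left(\Cc^2,\tfrac13(y=0);\ \ddiv(y^n+y^{-2}z^{3m})\right).$$
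Eliminating $x$ produces both a fractional boundary and a pole along it. This is the reason for the shape of Definition \ref{defn: L}.
\end{ex}

\noindent\textbf{Idea of the proof}. By \cite{HMX14}, a threshold $c+\delta$ comes from a Calabi--Yau pair of Picard number one. As in \cite{LMX24}, we use Birkar's theorems on complements and on Fano varieties to find a Mori fiber space, with a distinguished horizontal divisor $T$, whose fibers are bounded and account for $c$. When $r=1$ its base is a point, which is the situation of \cite{LMX24}. In general the base has dimension at most $r-1$, and we transfer $\delta$ to it by a canonical bundle formula which is linear in $\delta$. For the periodicity, we degenerate the cone over the Calabi--Yau pair along $T$, by the extended Rees algebra familiar from K-stability (cf. \cite{BLX22}). The new thresholds are found on hypersurfaces in the total space of this degeneration.

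The upper bounds for $r\geq2$ use the b-semiampleness theorem of Bakker, Filipazzi, Mauri, and Tsimerman \cite{BFMT25}. Parts (2) and (3) do not depend on it.

\medskip

\noindent\textbf{Further discussions}. For $r\leq2$, Theorem \ref{thm: main} places $\Lambda$ between $\lct(r)\cap(0,\epsilon)$ and a fixed multiple of $\lct(r)$. We have not been able to prove or disprove this for $r\geq3$.

\begin{ques}
In Theorem \ref{thm: main}(1), can $\LL(r,N)$ be replaced by $N\cdot\lct(r)$, or even by $N$ times the set of thresholds of monomial ideals in $r$ variables?
\end{ques}

At $c=0$ we have $r=d$, so the upper bound in (1) holds trivially. There the second form of the question is a variant, up to a bounded factor, of Koll\'ar's question whether $\HT_d$ consists of thresholds computed by Newton polyhedra \cite{Kol08}.

\section{Preliminaries}

Our terminology for pairs and for the minimal model program (MMP) follows \cite{KM98,BCHM10}, except that $a(P,X,B)$ denotes the \emph{log} discrepancy.

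\subsection{Thresholds, complements, and boundedness}

For the rest of the paper, $\Gamma\subset[0,1]\cap\Qq$ is a finite set which contains $0$, $1$, and every sum of its elements that is at most $1$. We define $\lct(d,\Gamma)$ in the same way as $\lct(d)$, but with the coefficients of $B$ in $\Gamma$. Thus $\lct(d)=\lct(d,\{0,1\})$.

\begin{defn}
Let $\gamma>0$. A \emph{Calabi--Yau pair of type $\gamma$} is a projective lc pair $(E,\Theta)$ with $K_E+\Theta\equiv0$ and
$$\Theta=\sum_Q\frac{m_Q-1+b_Q+k_Q\gamma}{m_Q}\,Q,$$
where $Q$ runs over the prime divisors on $E$, $m_Q\in\Nn^+$, $b_Q\in\Gamma$, $k_Q\in\Nn$, and some $k_Q$ is positive.
\end{defn}

\begin{thm}[{\cite[Theorems 1.1, 1.11, and Section 11]{HMX14}, \cite[Lemma 4.1]{LMX24}}]\label{thm: hmx}
\leavevmode
\begin{enumerate}
\item The set $\lct(d,\Gamma)$ satisfies the ACC and is contained in $\lct(d+1,\Gamma)$. Moreover, $\partial\lct(d+1,\Gamma)=\lct(d,\Gamma)\setminus\{1\}$.
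\item If $d\geq2$ and $\gamma\in\lct(d,\Gamma)\cap(0,1)$, then there is a $\Qq$-factorial klt Calabi--Yau pair $(E,\Theta)$ of type $\gamma$ with $\rho(E)=1$ and $1\leq\dim E\leq d-1$.
\item If there is an $n$-dimensional Calabi--Yau pair of type $\gamma$ which is not klt, then $\gamma\in\lct(n,\Gamma)$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.7]{Bir19}, \cite[Theorem 1.1]{Bir21}}]\label{thm: birkar}
Let $n$ and $p$ be positive integers.
\begin{enumerate}
\item There is a multiple $N_0$ of $p$ with the following property. If $(E,B)$ is a projective klt pair of dimension at most $n$, $-(K_E+B)$ is ample, and the coefficients of $B$ have the form $1-\frac{j}{pm}$ with $j\in\{0,\dots,p\}$ and $m\in\Nn^+$, then there is $\Delta\geq B$ such that $(E,\Delta)$ is lc and $N_0(K_E+\Delta)\sim0$.
\item The $\frac1p$-lc Fano varieties $F$ of dimension at most $n$ form a bounded family. In particular, a fixed multiple of $-K_F$ is very ample and has bounded degree.
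\end{enumerate}
\end{thm}

The next lemma is the usual Thom--Sebastiani property (cf. \cite{Kol08}).

\begin{lem}\label{lem: sum}
If $c_i\in\lct(d_i,\Gamma)$ for $i=1,2$ and $c_1+c_2\leq1$, then $c_1+c_2\in\lct(d_1+d_2,\Gamma)$.
\end{lem}
\begin{proof}
We may assume that $c_i=\lct(X_i,B_i;D_i)>0$. After shrinking $X_i$ and taking an index one cover, we have $D_i=\ddiv f_i$. Let $(X,B)$ be the product of the pairs $(X_i,B_i)$. Then $(X,B+c_1\ddiv f_1+c_2\ddiv f_2)$ is lc, so the ideal $(f_1,f_2)$ has threshold at least $c_1+c_2$. By Bertini's theorem, so does a general linear combination $f$ of $f_1$ and $f_2$. Let $v_i$ be a divisorial valuation computing $c_i$, scaled so that $v_i(f_i)=1$. The monomial valuation $v$ on $X$ extending $v_1$ and $v_2$ has log discrepancy $c_1+c_2$ with respect to $(X,B)$, and $v(f)\geq1$. Hence $\lct(X,B;\ddiv f)=c_1+c_2$.
\end{proof}

\subsection{Forms}

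Let $K$ be the function field of a variety. A \emph{$\Qq$-function} is an element $\varphi$ of $K^*\otimes\Qq$, written multiplicatively. A \emph{form} is a formal product $\Omega$ of a $\Qq$-function $\varphi$ and a non-zero rational differential of top degree. Both are considered up to constant factors. We say that $\varphi$ and $\Omega$ have \emph{index $q$} if $\varphi^q\in K^*$; we do not ask $q$ to be minimal.

On each normal model $V$ of $K$, the divisor $\Delta_V:=-\ddiv_V\Omega$ satisfies $K_V+\Delta_V\sim_{\Qq}0$, and the sub-pairs $(V,\Delta_V)$ are crepant to each other. Every sub-pair with $q(K_V+\Delta_V)\sim0$ comes from a form of index $q$. We put
$$A_\Omega(P):=1+\ord_P\Omega,\qquad A_\Omega(\lambda\ord_P):=\lambda A_\Omega(P)\quad(\lambda\in\Qq_{\geq0}).$$
Thus $A_\Omega(P)=a(P,V,\Delta_V)$ whenever $P$ has a center on $V$. We call $\Omega$ \emph{lc} if $A_\Omega\geq0$. We will use the following standard facts.
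\begin{enumerate}
\item[(F1)] $A_{\varphi\Omega}(v)=A_\Omega(v)+v(\varphi)$. In particular, if $\Omega_0,\Omega_1$ are lc, then so is $\Omega_0^{1-t}\Omega_1^t$ for $t\in[0,1]\cap\Qq$.
\item[(F2)] If $v$ is a divisorial valuation of a finite extension of $K$, then $A_\Omega(v)=A_\Omega(v|_K)$.
\item[(F3)] If $\Omega$ is lc, then $\Omega\wedge\frac{dx}x$ is an lc form on $K(x)$. If $v$ is a divisorial or trivial valuation of $K$ and $\tilde v(\sum h_ix^i)=\min_i\{v(h_i)+i\tilde v(x)\}$ is a \emph{Gauss extension} of $v$, with $\tilde v(x)\in\Qq$, then $A_{\Omega\wedge dx/x}(\tilde v)=A_\Omega(v)$.
\end{enumerate}

\subsection{Cones}\label{subsec: cones}

Let $V$ be a normal projective variety of positive dimension and $L$ an ample $\Qq$-divisor on $V$. Let $n_P$ be the denominator of $\mult_PL$. The \emph{cone} over $(V,L)$ is the normal variety
$$X=\Spec R,\qquad R=\bigoplus_{m\geq0}H^0(V,\lfloor mL\rfloor)x^m,$$
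with function field $\Cc(V)(x)$; see \cite{Dem88}. Each prime divisor $P$ on $V$ gives a prime divisor $\hat P$ on $X$, whose valuation is the Gauss extension of $n_P\ord_P$ with $x\mapsto n_P\mult_PL$. These are all the $\mathbb G_m$-invariant prime divisors on $X$. For $A=\sum a_PP$ we put $\hat A:=\sum n_Pa_P\hat P$. The following statements are immediate from this description and (F3).
\begin{enumerate}
\item[(C1)] If $A=\ddiv h+\lambda L$ for a $\Qq$-function $h$ and $\lambda\in\Qq$, then $\hat A=\ddiv(hx^\lambda)$.
\item[(C2)] If $-\ddiv_V\Omega=\sum\bigl(1-\frac{1-\beta_P}{n_P}\bigr)P$, then $-\ddiv_X(\Omega\wedge\frac{dx}x)=\sum\beta_P\hat P$.
\item[(C3)] The valuation $w:=\ord_x$ is centered at the vertex of $X$, and $A_{\Omega\wedge dx/x}(w)=0$.
\end{enumerate}

\subsection{The canonical bundle formula}

Let $\pi:Y\to Z$ be a contraction of normal projective varieties. A \emph{relative form} $\omega$ is the product of a $\Qq$-function on $Y$ and a non-zero rational relative differential of top degree. Assume that the sub-pair defined by $\omega$ on the generic fiber is sub-lc. For a form $\eta$ on $Z$ and a prime divisor $P$ over $Z$, we put
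$$\ell_P(\omega\wedge\eta):=\min\{A_{\omega\wedge\eta}(v)\mid v\text{ divisorial},\ v|_{\Cc(Z)}=\ord_P\},\qquad \wt_P(\omega):=\ell_P(\omega\wedge\eta)-A_\eta(P).$$
The first number is the lc threshold of the fiber over the generic point of $P$. The second one does not depend on $\eta$; compare the weight function of \cite{MN15}. The b-divisor $\Mm(\omega):=\sum_P\wt_P(\omega)P$ is the moduli part of the canonical bundle formula: on every model $Z'$ of $Z$,
\begin{equation}\label{eq: cbf}
K_{Z'}+\sum_{P\subset Z'}\bigl(1-\ell_P(\omega\wedge\eta)\bigr)P+\Mm(\omega)_{Z'}\sim_{\Qq}0.
\end{equation}
A b-divisor is \emph{b-free} if it is induced by a base point free Cartier divisor on some projective model.

\begin{thm}[{\cite[Theorem 1.5]{BFMT25}; see also \cite{HLS26}}]\label{thm: bfmt}
If $\omega$ defines an lc pair with effective boundary on the generic fiber, then a positive multiple of $\Mm(\omega)$ is b-free.
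\end{thm}

Effective versions for bounded fibers are discussed in \cite[Section 7]{BFMT25}. We also need linearity in a parameter, on an interval of uniform length.

\begin{lem}\label{lem: linear}
Let $n$ and $q$ be positive integers. Then there are positive integers $l$ and $\mu$ with the following property. Let $\pi:Y\to Z$ be as above, and assume that its general fiber $F$ is a $\frac1q$-lc Fano variety of dimension at most $n$. Let $\omega$ be a relative form and $\phi$ a $\Qq$-function on $Y$, both of index $q$, and put $\Delta_F:=-\ddiv_F\omega$ and $\Xi_F:=\ddiv_F\phi$. Assume that
\begin{itemize}
\item $\Delta_F\pm\frac1q\Xi_F\geq0$, and
\item $(F,\Delta_F+t\Xi_F)$ is lc for all sufficiently small $t\geq0$.
\end{itemize}
Then $\mu\Mm(\omega)$ and $\mu\Mm(\omega\phi^{-1/l})$ are b-free, and
$$\Mm(\omega\phi^{-t})=(1-lt)\,\Mm(\omega)+lt\,\Mm(\omega\phi^{-1/l})\qquad\text{for all }t\in[0,\tfrac1l]\cap\Qq.$$
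\end{lem}
\begin{proof}
\textbf{Step 1}. We first reduce to pullbacks of a single family.

\smallskip

By Theorem \ref{thm: birkar}(2), a fixed multiple of $-K_F$ embeds $F$ with bounded degree. Since $\Delta_F\equiv-K_F$, the integral divisors $q\Delta_F$ and $q\Xi_F$ have bounded coefficients and supports of bounded degree. We record $F$ and, for each possible pair of coefficients, the reduced divisor along which $(\Delta_F,\Xi_F)$ has these coefficients. Choosing a basis of anti-pluricanonical sections on the generic fiber, we obtain a rational map $\sigma$ from $Z$ to a fixed finite union $\mathcal H$ of products of Hilbert schemes. The points of $\mathcal H$ at which $F$ is a normal variety, $q(K_F+\Delta_F)\sim0$, $q\Xi_F\sim0$, and the two assumptions of the lemma hold form a constructible set.

By Noetherian induction, it suffices to prove the following for each irreducible locally closed subvariety $S$ of this set. There are a dense open subset $U\subset S$ and $\tau>0$ such that, whenever $\sigma$ sends the generic point of $Z$ into $U$, the b-divisor $\Mm(\omega\phi^{-t})$ is an affine function of $t\in[0,\tau]\cap\Qq$, and a multiple of it depending only on $S$ and $t$ is b-free.

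Let $\mathcal F\to S$ be the universal family. After shrinking $S$, there are a relative form $\omega_S$ and a $\Qq$-function $\phi_S$ on $\mathcal F$, both of index $q$, which define $\Delta_F$ and $\Xi_F$ on every fiber. Then $\omega$ and $\phi$ differ from $\sigma^*\omega_S$ and $\sigma^*\phi_S$ by $\Qq$-functions $\alpha$ and $\beta$ of index $q$ on $Z$. These factors change $\Mm(\omega\phi^{-t})$ by $\ddiv(\alpha\beta^{-t})$, so we may ignore them. We choose $\tau>0$ such that $\omega_t:=\omega_S\phi_S^{-t}$ defines an lc pair with effective boundary on the generic fiber of $\mathcal F\to S$ for $t\in[0,\tau]\cap\Qq$.

\medskip

\noindent\textbf{Step 2}. We compute the weights on a toroidal model.

\smallskip

By \cite[Theorem 1.1]{ADK13} and \cite[Proposition 4.4]{AK00}, the family $\mathcal F\to S$ is birational to an equidimensional toroidal morphism $\rho:(\mathcal Y,\Sigma_{\mathcal Y})\to(\bar S,\Sigma)$ of projective varieties, with $(\bar S,\Sigma)$ log smooth, such that $\omega_S$ and $\phi_S$ have no zeros or poles outside $\Sigma_{\mathcal Y}$. We also write $\rho:\Cone(\mathcal Y)\to\Cone(\bar S)$ for the map of cone complexes. It sends each cone onto a cone. Let $W_t$ be the divisor of $\omega_t$ as a section of the relative log canonical bundle. It is supported on $\Sigma_{\mathcal Y}$, so it defines a function $x\mapsto\langle x,W_t\rangle$ which is linear on each cone and affine in $t$. This function is non-negative on $\rho^{-1}(0)$, because the generic fiber is lc. Put
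$$\psi_t(y):=\min\{\langle x,W_t\rangle\mid\rho(x)=y\},\qquad y\in\Cone(\bar S).$$
The minimum is attained at a vertex of the polyhedral complex $\rho^{-1}(y)$. Hence, for $y$ in the relative interior of a cone $C$,
\begin{equation}\label{eq: psi}
\psi_t(y)=\min_{C'}\bigl\langle(\rho|_{C'})^{-1}(y),W_t\bigr\rangle,
\end{equation}
where $C'$ runs over the cones which $\rho$ maps bijectively onto $C$. In particular, $\psi_t$ is concave on the relative interior of $C$.

Let $U$ be a common dense open subset of $S$ and $\bar S\setminus\Sigma$ over which $\mathcal Y$ and $\mathcal F$ are fiberwise birational. Let $\sigma:Z\dashrightarrow U$ be a rational map and $P$ a prime divisor over $Z$. The orders of the components of $\Sigma$ along $P$ define a point $y_P\in\Cone(\bar S)$. We claim that
\begin{equation}\label{eq: trop}
\wt_P(\sigma^*\omega_t)=\psi_t(y_P).
\end{equation}
Indeed, on a neighborhood $Z^\circ$ of the generic point of $P$, the map $\sigma$ is a morphism of log schemes $(Z^\circ,P)\to(\bar S,\Sigma)$. The fine and saturated base change of $\rho$ is toroidal, and its relative log canonical bundle is the pullback of that of $\rho$. Its toroidal valuations extending $\ord_P$ map onto the rational points of $\rho^{-1}(y_P)$, since each stratum of $\mathcal Y$ maps onto a stratum of $\bar S$. At a valuation $v$ lying over $x$, we have $A_{\sigma^*\omega_t\wedge\eta}(v)-A_\eta(P)=\langle x,W_t\rangle$. Thresholds of toroidal sub-pairs are computed by toroidal valuations, so \eqref{eq: trop} follows.

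\medskip

\noindent\textbf{Step 3}. We show that $\psi_t$ is linear on each cone, and conclude.

\smallskip

We apply Theorem \ref{thm: bfmt} to a compactification of $\mathcal F\to S$, and \eqref{eq: trop} to the identity map. We obtain $\mu_t\in\Nn^+$ and $h_1,\dots,h_k\in\Cc(S)^*$ such that
\begin{equation}\label{eq: free}
\mu_t\psi_t(y_P)=-\min_i\ord_Ph_i
\end{equation}
for all prime divisors $P$ over $\bar S$. Since $\psi_t(0)=0$, the $h_i$ are regular on $\bar S\setminus\Sigma$. The value of a monomial valuation on $h_i$ is therefore a continuous concave function on each cone, and \eqref{eq: free} shows that $\psi_t$ is continuous and convex on the rational points of each cone. By \eqref{eq: psi}, it is linear there.

Hence $\psi_t$ is the function attached to a $\Qq$-divisor $M_t$ supported on $\Sigma$, and \eqref{eq: free} says that the $h_i$ generate $\mathcal O_{\bar S}(\mu_tM_t)$. By \eqref{eq: psi}, each of the finitely many coefficients of $M_t$ is the minimum of finitely many affine functions of $t$. After decreasing $\tau$, the divisor $M_t$ is affine in $t\in[0,\tau]$. By \eqref{eq: trop}, $\Mm(\sigma^*\omega_t)$ is induced by $\sigma^*M_t$, on any projective model of $Z$ where $\sigma$ is a morphism to $\bar S$. This proves the assertion of Step 1.
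\end{proof}

\section{Fibrations attached to log canonical thresholds}

\begin{setup}\label{setup}
We fix $d\geq2$ and an accumulation point $c$ of $\lct(d,\Gamma)$ of order $r$. By Theorem \ref{thm: hmx}(1), $c$ is a rational number in $[0,1)$. A quantity is called \emph{bounded} if it is bounded in terms of $d$, $\Gamma$, and $c$. Let $p$ be a common denominator of $\Gamma\cup\{c\}$, and let $N_0$ be given by Theorem \ref{thm: birkar}(1) for $n=d-1$.

Let $\gamma=c+\delta\in\lct(d,\Gamma)\cap(c,1)$, and let $(E,\Theta)$ be given by Theorem \ref{thm: hmx}(2). We put
$$D:=\sum_Q\frac{k_Q}{m_Q}Q.$$
This divisor is ample, the pair $(E,\Theta-\delta D)$ is klt, and $-(K_E+\Theta-\delta D)\equiv\delta D$. Hence there is $G\geq0$ such that
$$\Delta:=\Theta-\delta D+G$$
satisfies $N_0(K_E+\Delta)\sim0$ and $(E,\Delta)$ is lc. Since $E$ is a klt Fano variety, $K_E+\Theta\sim_{\Qq}0$ and $G\sim_{\Qq}\delta D$. In particular, $G\neq0$. Let $\Omega_\Theta$ and $\Omega_\Delta$ be the forms defining $\Theta$ and $\Delta$. We write $A_\Theta,A_\Delta$ for their log discrepancies and $\Theta_Y,\Delta_Y$ for the sub-boundaries they define on a model $Y$. For each prime divisor $Q$ on $E$ we have
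\begin{equation}\label{eq: G}
m_Q\mult_QG=1-b_Q-k_Qc-m_QA_\Delta(Q)\in\tfrac1{N_0}\Zz\cap[0,1].
\end{equation}
In particular, $m_Q\leq N_0$ unless $A_\Delta(Q)=0$.

A $\Qq$-factorial projective variety $Y$ birational to $E$ is \emph{admissible} if $A_\Delta(P)=0$ for every prime divisor $P$ on $Y$ which is exceptional over $E$. For a $\Qq$-divisor $A$ on $E$, we then let $A^\circ$ be its strict transform on $Y$ with all components of $\lfloor\Delta_Y\rfloor$ removed.
\end{setup}

\begin{thm}\label{thm: fibration}
In Set-up \ref{setup}, assume that $c>0$. There are a bounded multiple $q$ of $N_0$ and $\epsilon_0>0$ depending only on $d,\Gamma,c$ with the following property. If $\delta<\epsilon_0$, then there is a Mori fiber space $\pi:Y\to Z$, with $Y$ admissible and $\frac1{N_0}$-lc and with general fiber $F$, such that:
\begin{enumerate}
\item $G^\circ|_F=0$ and $D^\circ|_F\neq0$.
\item Exactly one component $T$ of $\lfloor\Delta_Y\rfloor$ dominates $Z$.
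\item $\Xi_F:=\frac1\delta(\Theta_Y-\Delta_Y)|_F$ satisfies $q\Xi_F\sim0$ and $\Delta_Y|_F\pm\frac1q\Xi_F\geq0$.
\item $\dim Z\leq r-1$.
\end{enumerate}
\end{thm}

For a $\Qq$-divisor $A$ on such a $Y$, we let $\deg A$ be the degree of $A|_F$ in the fixed anti-pluricanonical embedding of Theorem \ref{thm: birkar}(2). A prime divisor has positive integer degree if it dominates $Z$, and degree zero otherwise. There is a bounded $C_0$ with $\deg\Delta_Y=\deg(-K_Y)\leq C_0$. Since $cD^\circ\leq\Delta_Y$, we have
\begin{equation}\label{eq: degD}
\deg D^\circ\leq C_0/c.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: fibration}]
\textbf{Step 1}. We collect some properties of admissible models.

\smallskip

Let $Y$ be admissible. For $0<\varepsilon\ll1$, the pair $(E,(1-\varepsilon)\Delta)$ is klt and log Fano, and the divisors on $Y$ which are exceptional over $E$ have log discrepancy less than $1$ with respect to it. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Qq$-factorial model $W\to E$ which extracts exactly these divisors. Then $W$ is of Fano type, and $W\dashrightarrow Y$ is a birational contraction. Pushing forward $-K_W$ and the pullback of $D$, we see that $-K_Y$ and $D^\circ+\lfloor\Delta_Y\rfloor$ are big. Moreover,
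\begin{equation}\label{eq: relation}
0\sim_{\Qq}\Theta_Y-\Delta_Y=\delta D^\circ-G^\circ-\sum_{T\subset\lfloor\Delta_Y\rfloor}A_\Theta(T)\,T,
\end{equation}
and all the numbers $A_\Theta(T)$ are positive.

If $(Y,\Delta_Y)$ is dlt, then $Y$ is $\frac1{N_0}$-lc. Indeed, a divisor $P$ over $Y$ either has $A_\Delta(P)\geq\frac1{N_0}$, or is an lc place, in which case $Y$ is smooth at the generic point of its center. Running a $K_Y$-MMP on a $\Qq$-factorial dlt modification of $(E,\Delta)$, we thus obtain a Mori fiber space whose total space is admissible and $\frac1{N_0}$-lc. Among all such Mori fiber spaces, we choose $\pi:Y\to Z$ with $\dim F$ minimal.

\medskip

\noindent\textbf{Step 2}. We prove (1).

\smallskip

Let $\epsilon_0:=c/(C_0N_0^2)$. By \eqref{eq: relation} and \eqref{eq: degD}, $\deg G^\circ\leq\delta\deg D^\circ<1/N_0^2$. By \eqref{eq: G}, the non-zero coefficients of $G^\circ$ are at least $1/N_0^2$. Hence $G^\circ|_F=0$, and
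\begin{equation}\label{eq: degrees}
\delta\deg D^\circ=\sum_{T\subset\lfloor\Delta_Y\rfloor}A_\Theta(T)\deg T.
\end{equation}
Since $D^\circ+\lfloor\Delta_Y\rfloor$ is big, both sides are positive. This proves (1), and shows that some component of $\lfloor\Delta_Y\rfloor$ dominates $Z$.

\medskip

\noindent\textbf{Step 3}. We prove (2).

\smallskip

Suppose that two distinct components $T_1,T_2$ of $\lfloor\Delta_Y\rfloor$ dominate $Z$. If $F=\mathbb P^1$, then $\Delta_Y|_F\geq(T_1+T_2+cD^\circ)|_F$ has degree greater than $2$, which is impossible. So $\dim F\geq2$.

Since $\rho(Y/Z)=1$, there are positive integers $n_1,n_2$ such that the $n_iT_i$ are Cartier and $n_1T_1-n_2T_2\sim\pi^*A$ for a Cartier divisor $A$ on $Z$. Let $Y'$ be the normalized blow-up of the ideal $\mathcal O_Y(-n_1T_1)+\mathcal O_Y(-n_2T_2)$. The pencil spanned by $n_1T_1$ and $n_2T_2$ gives a surjective morphism from $Y'$ to a $\mathbb P^1$-bundle $Z_1$ over $Z$.

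The fibers of $Y'\to Y$ have dimension at most one, so each exceptional divisor dominates a component of $T_1\cap T_2$. Near a general point of this component, the lc pair $(Y,T_1+T_2)$ is toroidal by \cite[Theorem 4.15]{KM98}, and our ideal is monomial. Hence every exceptional divisor is an lc place of $(Y,\Delta_Y)$.

A $\Qq$-factorial dlt modification $Y''$ of $(Y',\Delta_{Y'})$ is therefore admissible and $\frac1{N_0}$-lc. Since $-K_{Y''}$ is big and $\dim Z_1<\dim Y''$, a $K_{Y''}$-MMP over $Z_1$ ends with a Mori fiber space. Its fibers have dimension less than $\dim F$, which contradicts the choice of $\pi$.

\medskip

\noindent\textbf{Step 4}. We prove (3) and (4).

\smallskip

By \eqref{eq: relation} and \eqref{eq: degrees},
$$\Xi_F=\Bigl(D^\circ-\frac{\deg D^\circ}{\deg T}\,T\Bigr)\Big|_F.$$
The divisor $N_0!D^\circ$ is integral, and $\deg D^\circ$ and $\deg T$ are bounded. So the coefficients of $\Xi_F$ belong to a fixed finite set. Its support is contained in that of $\Delta_Y|_F$, and $\Xi_F\sim_{\Qq}0$. To prove (3), it remains to bound the order $j$ of a torsion Weil divisor class on $F$. The associated cyclic cover is a $\frac1{N_0}$-lc Fano variety whose anticanonical volume is $j$ times that of $F$. So $j$ is bounded by Theorem \ref{thm: birkar}(2).

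By (1) and (2), $(F,\Delta_Y|_F)$ is a Calabi--Yau pair of type $c$ which is not klt. By Theorem \ref{thm: hmx}(3), $c\in\lct(\dim F,\Gamma)$. Since $c$ has order $r$, Theorem \ref{thm: hmx}(1) gives $\dim F\geq d-r$. Hence $\dim Z\leq(d-1)-(d-r)=r-1$.
\end{proof}

\section{Periodicity of log canonical thresholds}

\begin{thm}\label{thm: periodic}
Let $c$ be an accumulation point of $\lct(d,\Gamma)$. Then there are $N\in\Nn^+$ and $\epsilon>0$ such that, if $0<\delta<\epsilon$ and $c+\delta\in\lct(d,\Gamma)$, then $c+\frac{\delta}{1+N\delta}\in\lct(d,\Gamma)$.
\end{thm}
\begin{proof}
If $d=1$, then $c=0$ and $\delta=\frac{1-b}k$ with $b\in\Gamma$, and we may take $N$ to be a common denominator of $\Gamma$. So we assume that $d\geq2$ and use Set-up \ref{setup}.

\medskip

\noindent\textbf{Step 1}. We pass to a cone and treat the case $c=0$.

\smallskip

Choose an ample $\Qq$-divisor $L$ on $E$ whose coefficient along each $Q$ has denominator $m_Q$. Let $X=\Spec R$ be the cone over $(E,L)$, and put $B:=\sum b_Q\hat Q$. The divisor $\hat D$ is integral, and so is $N_0\hat G$ by \eqref{eq: G}. Since $\rho(E)=1$, (C1) gives $\Qq$-functions $f$ and $g$ with
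$$\hat D=\ddiv f,\qquad\hat G=\ddiv g,\qquad w(f)>0,\qquad w(g)>0.$$
Put $\Omega:=g\,\Omega_\Delta\wedge\frac{dx}x$. By (C2), $-\ddiv_X\Omega=B+c\hat D$. The forms $f^{-\delta}\Omega$ and $\Omega_\Theta\wedge\frac{dx}x$ have the same divisor on $X$, so they are equal. Thus $f^{-\delta}\Omega$ and $g^{-1}\Omega$ are lc, and both have log discrepancy $0$ at $w$.

Let $N\in\Nn^+$ and $\delta':=\frac{\delta}{1+N\delta}$, so that $\frac{\delta'}\delta+N\delta'=1$. By (F1),
\begin{equation}\label{eq: mean}
(fg^N)^{-\delta'}\Omega=(f^{-\delta}\Omega)^{\delta'/\delta}\,(g^{-1}\Omega)^{N\delta'}\ \text{ is lc and has log discrepancy $0$ at $w$.}
\end{equation}
If $c=0$, this shows that $\lct(X,B;\hat D+N_0\hat G)=\frac{\delta}{1+N_0\delta}$, and we are done.

From now on we assume that $c>0$ and $\delta<\epsilon_0$, and we let $Y\to Z$ and $T$ be as in Theorem \ref{thm: fibration}. Our aim is to find a variety on which $\Omega$ defines a boundary of the form $B'+c\ddiv(fg^N)$.

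\medskip

\noindent\textbf{Step 2}. We degenerate $X$ along $T$.

\smallskip

For a $\Qq$-divisor $A$ on $E$, put $\xi(A):=N_0!\deg A^\circ$. The components $Q$ which survive in $A^\circ$ have $m_Q\leq N_0$. Hence $\xi(L)$ is an integer. By Theorem \ref{thm: fibration}(1) and \eqref{eq: degD}, $\xi(G)=0$ and $e:=\xi(D)$ is a bounded positive integer. For $h\in\Cc(E)^*$ we have $\deg\ddiv_Yh=0$, so Theorem \ref{thm: fibration}(2) gives
$$\xi(\ddiv_Eh+mL)=m\,\xi(L)-N_0!\deg T\cdot\ord_Th.$$
Let $\nu$ be the Gauss extension of $N_0!\deg T\cdot\ord_T$ to $\Cc(E)(x,z)$ with $\nu(x)=-\xi(L)$ and $\nu(z)=1$. Its value group is $\Zz$, and $\nu(hx^m)=-\xi(\ddiv_Eh+mL)$. Therefore
$$\nu\leq0\text{ on }R\setminus\{0\},\qquad\nu(f)=-e,\qquad\nu(g)=0.$$
Consider the normal domain
$$\mathcal R:=\{\varphi\in R[z,z^{-1}]\mid\nu(\varphi)\geq0\}\subset R[z].$$
We check that it is finitely generated. Let $u:W\to E$ be the model of Fano type from Step 1 of the proof of Theorem \ref{thm: fibration}; the divisor $T$ lies on $W$. The coefficient of $x^mz^i$ in $\mathcal R$ is
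$$H^0\bigl(W,\lfloor m\,u^*L-\max\{0,\lambda(m,i)\}\,T\rfloor\bigr)$$
for a rational linear form $\lambda$. So $\mathcal R$ is the sum of two multi-section rings on $W$, which correspond to $\lambda\geq0$ and $\lambda\leq0$. Both are finitely generated by \cite[Corollary 1.3.2]{BCHM10}.

Let $\mathcal X:=\Spec\mathcal R$. We have $\{z\neq0\}=X\times\mathbb G_m$. The ideal $z\mathcal R=\{\nu\geq1\}$ is prime, so $\mathcal X_0:=\ddiv z$ is a prime divisor, with valuation $\nu$. Let $\mathcal B,\mathcal D,\mathcal G$ be the closures of the products of $B,\hat D,\hat G$ with $\mathbb G_m$. Then
$$\mathcal D=\ddiv(fz^e),\qquad\mathcal G=\ddiv g.$$
By (F3), the form $g^{-1}\Omega\wedge\frac{dz}z$ is lc, and it has log discrepancy $0$ at $\nu$ because $A_\Delta(T)=0$. Hence
\begin{equation}\label{eq: total}
(\mathcal X,\mathcal X_0+\mathcal B+c\mathcal D+\mathcal G)\text{ is lc},\qquad-\ddiv_{\mathcal X}(\Omega\wedge dz)=\mathcal B+c\mathcal D.
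\end{equation}

\medskip

\noindent\textbf{Step 3}. We construct a hypersurface $X'$ in a cover of $\mathcal X$.

\smallskip

We replace $X$ and $\mathcal X$ by their normalizations in the field extensions obtained by adjoining $g^{N_0}$, and all divisors by their pullbacks. Since $N_0\mathcal G$ is integral, these covers are \'etale in codimension one. So the coefficients of our divisors do not change, and \eqref{eq: mean} and \eqref{eq: total} remain true by (F2), for an extension of $w$. We still have $\{z\neq0\}=X\times\mathbb G_m$ and $\mathcal O(\mathcal X)\subset\mathcal O(X)[z]$. Now $g^{N_0}$ is a regular function on $\mathcal X$.

Let $j\geq2$ be an integer, put $s:=g^{jN_0}$, and let $X'$ be the normalization of the hypersurface $\{z=s\}\subset\mathcal X$. The function $s$ vanishes on no component of $\mathcal X_0$, so this hypersurface is the closure of the graph of $s$ over $X\cap\{s\neq0\}$. The substitution $z\mapsto s$ defines a birational morphism $X\to X'$. In particular, $w$ has a center on $X'$.

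We claim that $\mathcal X$ and $\{z=s\}$ are smooth at each codimension one point $\zeta$ of $\{z=s\}$. This is clear if $z(\zeta)\neq0$. Otherwise $\zeta$ is a codimension two point of $\mathcal X$ which lies on $\mathcal X_0$ and on $\mathcal G$. By \eqref{eq: total}, the pair $(\mathcal X,\mathcal X_0+\mathcal B+c\mathcal D)$ is plt at $\zeta$. So $\mathcal X_0$ is normal at $\zeta$ by \cite[Proposition 5.51]{KM98}, hence regular there. Since $\mathcal X_0=\ddiv z$, the local ring of $\mathcal X$ at $\zeta$ is regular and $z\notin\mathfrak m_\zeta^2$. As $s\in\mathfrak m_\zeta^2$, we get $z-s\notin\mathfrak m_\zeta^2$, which proves the claim.

\medskip

\noindent\textbf{Step 4}. We compute the threshold on $X'$.

\smallskip

By the claim, $B':=\mathcal B|_{X'}$ and $D':=\mathcal D|_{X'}=\ddiv(fs^e)$ are well defined, $D'$ is an effective Weil divisor, and the coefficients of $B'$ are sums of elements of $\Gamma$. The residue of $\Omega\wedge\frac{dz}{z-s}$ along $X'$ is $\Omega$. So adjunction and \eqref{eq: total} give $-\ddiv_{X'}\Omega=B'+cD'$. With $N:=jN_0e$, we obtain
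$$B'+(c+t)D'=-\ddiv_{X'}\bigl((fg^N)^{-t}\Omega\bigr)\qquad(t\in\Qq).$$
By \eqref{eq: mean}, $(X',B'+(c+\delta')D')$ is lc and $w$ is an lc place of it. Since $w(D')>0$, we have $\lct(X',B';D')=c+\delta'$. The coefficients of $B'$ are at most $1$, so they belong to $\Gamma$. As $\dim X'\leq d$, we get $c+\delta'\in\lct(d,\Gamma)$.

Finally, $e$ is bounded and $j\geq2$ is arbitrary. So any common multiple $N$ of the possible values of $2N_0e$ works for all $\delta<\min\{\epsilon_0,1-c\}$.
\end{proof}

\section{Local models of log canonical thresholds}

We begin with a projective counterpart of Definition \ref{defn: L}.

\begin{defn}
Let $N\in\Nn^+$ and $\delta\in(0,1)\cap\Qq$. An \emph{$N$-model} of $\delta$ consists of a normal projective variety $V$ of positive dimension, an ample $\Qq$-divisor $L$ on $V$, and a family of divisors
\begin{equation}\label{eq: Phi}
\Phi(t)=\sum_P\Bigl(1-\frac{1-\beta_P(t)}{n_P}\Bigr)P,
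\end{equation}
where $n_P$ is the denominator of $\mult_PL$, such that
\begin{enumerate}
\item each $\beta_P$ is an affine function with coefficients in $\frac1N\Zz$ which is non-negative on $[0,\frac1N]$,
\item $K_V+\Phi(t)\sim_{\Qq}(t-\delta)\lambda L$ for some $\lambda\in\Qq_{>0}$ and all $t\in\Qq$, and
\item $(V,\Phi(0))$ is lc and $(V,\Phi(\delta))$ is klt.
\end{enumerate}
Its \emph{dimension} is $\dim V$.
\end{defn}

\begin{lem}\label{lem: model to L}
If $\delta$ has an $N$-model of dimension $n$, then $\delta\in\LL(n+1,N)$.
\end{lem}
\begin{proof}
Let $X$ be the cone over $(V,L)$, and write $\sum\beta_P(t)\hat P=B+tD$. By (C1), $D=\ddiv f$ for a $\Qq$-function $f$ with $w(f)=\lambda>0$. By (C2), (C3), and (F3), $(X,B+\delta D)$ is lc and $w$ is an lc place of it. For a general $G\sim_{\Qq}\delta\lambda L$, the pair $(V,\Phi(0)+G)$ is lc and defined by a form. So $(X,B+\hat G)$ is lc, and $(X,B)$ is lc by (C1). Therefore $\delta=\lct(X,B;D)\in\LL(n+1,N)$.
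\end{proof}

\begin{lem}\label{lem: curve}
For each $N\in\Nn^+$ there is $I\in\Nn^+$ such that $\frac\delta I\in\HT_2$ whenever $\delta$ has an $N$-model of dimension one.
\end{lem}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $N$. The set $\HT_2$ contains $1$ and is stable under division by positive integers. So it suffices to find a bounded $I$ for each $\delta$, and we are done whenever the numerator of $\delta$ is bounded.

\medskip

\noindent\textbf{Step 1}. We reduce to the case in which there are a bounded integer $C\geq1$ and integers $n_1,n_2,k\geq1$, $k_1,k_2\geq-C$, and $\alpha_1,\alpha_2\in[0,C]$, not both zero, such that
\begin{equation}\label{eq: two points}
\lambda_i:=\frac{\alpha_i-k_i\delta}{n_i}\geq0\quad(i=1,2),\qquad\lambda_1+\lambda_2=k\delta.
\end{equation}

We have $V=\mathbb P^1$. Let $P_1,\dots,P_m$, with $m\geq2$, include all points which appear in \eqref{eq: Phi}. Put $n_i:=n_{P_i}$, and order the points so that $n_1\geq n_2\geq\cdots$. Write $1-\beta_{P_i}(t)=\alpha_i-k_it$. Then $\alpha_i,k_i\in\frac1N\Zz$, $0\leq\alpha_i\leq1$, $k_i\geq-N$, and $\lambda_i:=(\alpha_i-k_i\delta)/n_i>0$. Since $\deg\Phi(0)<2$, we have $n_i\leq2$ for $i\geq3$. The conditions $\deg\Phi(\delta)=2$ and $\deg\Phi(0)<2$ now read
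$$\lambda_1+\lambda_2=b+k\delta,\qquad\frac{\alpha_1}{n_1}+\frac{\alpha_2}{n_2}>b,$$
where $b:=\sum_{i\geq3}(1-\frac{\alpha_i}{n_i})\geq0$ and $k:=\sum_{i\geq3}\frac{k_i}{n_i}$ lie in $\frac1{2N}\Zz$.

If $n_1<8N^2$, then $\delta$ has bounded numerator. So assume that $n_1\geq8N^2$. If $b>0$, then $\frac{\alpha_2}{n_2}>\frac1{2N}-\frac1{n_1}$, so $n_2<4N$. The number $\frac{\alpha_2}{n_2}-b\in\frac1{2Nn_2}\Zz$ exceeds $-\frac1{n_1}$, so it is non-negative. In this case we replace $(\alpha_2,k_2,n_2,k)$ by $(\frac{\alpha_2}{n_2}-b,\,0,\,1,\,k+\frac{k_2}{n_2})$ and $b$ by $0$. In both cases \eqref{eq: two points} holds with $k>0$, and we multiply it by a bounded common denominator of the $\alpha_i$, the $k_i$, and $k$.

\medskip

\noindent\textbf{Step 2}. We bring a bounded multiple of $1/\delta$ into the form \eqref{eq: plane}.

\smallskip

The conditions of Step 1 are symmetric, so we may assume that $\alpha_1n_2\leq\alpha_2n_1$. Then $\alpha_2\geq1$. Put
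$$K:=k_2+kn_2,\qquad j_1:=n_2,\qquad j_2:=\alpha_1K-\alpha_2k_1,\qquad n:=\alpha_2n_1+\alpha_1n_2\leq2\alpha_2n_1.$$
Solving \eqref{eq: two points}, we find
$$\frac{\alpha_2}\delta=K-\theta=\frac{\alpha_2(Kn_1+k_1n_2)}n,\qquad\text{where}\quad\theta:=\frac{n_2\lambda_1}{\delta}=\frac{j_1j_2}n\geq0.$$
In particular $K\geq1$, and then $j_1\leq(C+1)K$ and $j_2\leq C(C+1)K$. If $\theta=0$ or $n_1<2C(C+1)$, then $\delta$ has bounded numerator. Otherwise $j_2\geq1$ and $Kn_1+k_1n_2\geq\frac12Kn_1$, so $K-\theta\geq\frac14K$.

Let $M:=4C(C+1)$. The interval $[M\theta,MK]$ has length at least $\max\{j_1,j_2\}$, so it contains a multiple $j_i'$ of $j_i$ for $i=1,2$. Then $n':=j_1'j_2'/\theta$ is an integer, $Mj_i'\leq\min\{M^2K,n'\}$, and
$$\frac{M^2\alpha_2}\delta=M^2K-\frac{(Mj_1')(Mj_2')}{n'}.$$
By Example \ref{ex: plane}, $\delta/(M^2\alpha_2)\in\HT_2$.
\end{proof}

\begin{thm}\label{thm: reduction}
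Let $c$ be an accumulation point of $\lct(d,\Gamma)$ of order $r$. Then there are $N\in\Nn^+$ and $\epsilon>0$ such that, if $0<\delta<\epsilon$ and $c+\delta\in\lct(d,\Gamma)$, then either $\delta\in\LL(1,N)$, or $\delta$ has an $N$-model of dimension at most $r-1$.
\end{thm}
\begin{proof}
The case $d=1$ is clear, so we use Set-up \ref{setup}. If $c=0$, then $r=d$, and $E$ with the functions $\beta_Q(t)=b_Q+k_Qt$ is a $p$-model of $\delta$. So we assume that $c>0$ and $\delta<\epsilon_0$, and let $\pi:Y\to Z$ and $q$ be as in Theorem \ref{thm: fibration}.

Fix a non-zero rational differential $\eta$ of top degree on $Z$, and write $\Omega_\Delta=\omega\wedge\eta$. The relative form $\omega$ has index $N_0$. By Theorem \ref{thm: fibration}(3), there is a $\Qq$-function $\phi$ of index $q$ on $Y$ with $\ddiv_F\phi=\Xi_F$. The forms $\Omega_\Theta$ and $\phi^{-\delta}\Omega_\Delta$ have the same divisor on the generic fiber of $\pi$, so
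\begin{equation}\label{eq: Theta}
\Omega_\Theta=\omega\phi^{-\delta}\wedge\eta'
\end{equation}
for a form $\eta'$ on $Z$.

\medskip

\noindent\textbf{Step 1}. We treat the case in which $\ord_Q$ is trivial on $\Cc(Z)$ for some component $Q$ of $G$. This includes the case $\dim Z=0$.

\smallskip

By \eqref{eq: Theta}, $A_\Theta(Q)=A_\Delta(Q)-\delta\ord_Q\phi$. Since $\Theta-\Delta=\delta D-G$, this means that
$$m_Q\mult_QG=\delta\,(k_Q-m_Q\ord_Q\phi).$$
The left side lies in $\frac1q\Zz\cap(0,1]$ by \eqref{eq: G}, and the last factor lies in $\frac1q\Zz$. So $\delta\in\LL(1,q)$ by \eqref{eq: L1}.

From now on we assume that we are not in this case. By convexity, $(F,\Delta_Y|_F+t\Xi_F)$ is lc for $t\in[0,\delta]$, so Lemma \ref{lem: linear} applies to $\omega$ and $\phi$. Let $l$ and $\mu\geq2$ be the resulting bounded integers. We put $N:=ql\mu$ and assume that $\delta<\frac1N$.

\medskip

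\noindent\textbf{Step 2}. We construct a family $\Phi(t)$ on a model of $Z$.

\smallskip

If $Q$ is a prime divisor on $E$ and $\ord_Q$ is non-trivial on $\Cc(Z)$, then $\ord_Q|_{\Cc(Z)}=e\ord_P$ for a prime divisor $P$ over $Z$ and some $e\in\Nn^+$. We call the divisors $P$ arising in this way \emph{visible}. All but finitely many divisors on $Z$ are visible, and all but finitely many visible divisors lie on $Z$. For each visible $P$ we choose one such $Q$, and we choose a component of $G$ whenever possible.

Let $Z'$ be a smooth projective model of $Z$ which contains all visible divisors, and on which $\mu\Mm(\omega)$ and $\mu\Mm(\omega\phi^{-1/l})$ are induced by free divisors. Let $J$ be the sum of the prime divisors on $Z'$ which are not visible. After blowing up further, we may assume that $J$ and the divisors $P$ with $\ell_P(\Omega_\Delta)\neq1$ or $\ell_P(\Omega_\Theta)\neq1$ together have simple normal crossings.

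For a visible $P$, with the chosen $Q$ and $e$, and for $t\in[0,\frac1l]\cap\Qq$, put
$$x_P(t):=A_{\omega\phi^{-t}\wedge\eta}(Q)-e\,\ell_P(\omega\phi^{-t}\wedge\eta).$$
This number is non-negative by the definition of $\ell_P$. By Lemma \ref{lem: linear}, it is an affine function of $t$ with coefficients in $\frac1N\Zz$. It does not change if $\eta$ is replaced by $\eta'$, so
$$x_P(0)=A_\Delta(Q)-e\,\ell_P(\Omega_\Delta),\qquad x_P(\delta)=A_\Theta(Q)-e\,\ell_P(\Omega_\Theta).$$
We define
$$n_P:=em_Q,\qquad\beta_P(t):=b_Q+k_Q(c+t)+m_Qx_P(t).$$
Then $\beta_P$ has coefficients in $\frac1N\Zz$ and is non-negative on $[0,\frac1N]$. Moreover, $n_P=1$ and $\beta_P=0$ for all but finitely many $P$. Using $m_QA_\Theta(Q)=1-b_Q-k_Q(c+\delta)$ and \eqref{eq: G}, we get
\begin{equation}\label{eq: beta}
\frac{1-\beta_P(\delta)}{n_P}=\ell_P(\Omega_\Theta),\qquad\frac{1-\beta_P(0)}{n_P}=\ell_P(\Omega_\Delta)+\frac{\mult_QG}e.
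\end{equation}
Let $H_0\in|\mu\Mm(\omega)_{Z'}|$ and $H_1\in|\mu\Mm(\omega\phi^{-1/l})_{Z'}|$ be general, and put
$$\Phi(t):=\sum_{P\text{ visible}}\Bigl(1-\frac{1-\beta_P(t)}{n_P}\Bigr)P+\frac{1-lt}\mu H_0+\frac{lt}\mu H_1,\qquad G':=\sum_{P\text{ visible}}\frac{\mult_QG}eP.$$
Along the components of $H_0$ and $H_1$ we have $n_P=1$, and we redefine $\beta_P$ to be $\frac{1-lt}\mu$ and $\frac{lt}\mu$ respectively. Then $\Phi(t)$ has the form \eqref{eq: Phi} and satisfies condition (1) for an $N$-model. Since $G\neq0$ and we are not in the case of Step 1, we have $G'\neq0$.

We have $\ell_P(\Omega_\Theta)>0$ and $\ell_P(\Omega_\Delta)\geq0$ for all $P$. By \eqref{eq: cbf}, \eqref{eq: beta}, and Lemma \ref{lem: linear}, there are $\Qq$-divisors $J_\Theta$ and $J_\Delta$ supported on $J$ such that
\begin{equation}\label{eq: two pairs}
K_{Z'}+\Phi(\delta)+J_\Theta\sim_{\Qq}0,\qquad K_{Z'}+\Phi(0)+G'+J_\Delta\sim_{\Qq}0.
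\end{equation}
The first sub-pair is sub-klt and the second one is sub-lc.

\medskip

\noindent\textbf{Step 3}. We contract $J$.

\smallskip

Let $\tilde E$ be a resolution of $E$ with a morphism to $Z'$. Since every visible divisor lies on $Z'$, no prime divisor on $E$ has its center on $Z'$ inside $J$. So the pullback of $J$ to $\tilde E$ is exceptional over $E$, and $J$ has numerical dimension zero.

For rational $0<\varepsilon\ll1$, the pair $(Z',\Phi(\delta)+(1-\varepsilon)J)$ is klt. Its log canonical divisor is $\Qq$-linearly equivalent to $J':=(1-\varepsilon)J-J_\Theta$, which is effective with support $J$. A klt pair of numerical dimension zero has a minimal model \cite[Theorem 1.1]{Gon11}; let $Z'\dashrightarrow Z''$ be one for our pair. It contracts exactly the components of the negative part of the divisorial Zariski decomposition of $J'$. This negative part is $J'$ itself, so the contracted divisors are exactly the components of $J$.

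We keep the notation $\Phi(t)$ and $G'$ for push-forwards. By \eqref{eq: two pairs}, on the $\Qq$-factorial variety $Z''$ the pair $(Z'',\Phi(\delta))$ is klt, the pair $(Z'',\Phi(0)+G')$ is lc, and both have $\Qq$-linearly trivial log canonical divisor. Moreover, $G'\neq0$ on $Z''$.

\medskip

\noindent\textbf{Step 4}. We construct the $N$-model.

\smallskip

By Step 3, $K_{Z''}+\Phi(t)\sim_{\Qq}\frac{t-\delta}\delta G'$, and $(Z'',\Phi(\frac\delta2))$ is klt. So a $(K_{Z''}+\Phi(\frac\delta2))$-MMP ends with a Mori fiber space $Z'''\to Z_0$, on which $G'$ is relatively ample. This MMP is crepant for the two pairs of Step 3. Hence $(Z''',\Phi(\delta))$ is klt and $(Z''',\Phi(0))$ is lc.

Let $L$ be an ample $\Qq$-divisor on $Z'''$ whose coefficient along each $P$ has denominator $n_P$. Since $\rho(Z'''/Z_0)=1$, the divisor $G'$ is $\Qq$-linearly equivalent over $Z_0$ to a positive multiple of $L$. Therefore a general fiber $V$ of $Z'''\to Z_0$, with the restrictions of $L$ and $\Phi(t)$, is an $N$-model of $\delta$. By Theorem \ref{thm: fibration}(4), $\dim V\leq\dim Z\leq r-1$.
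\end{proof}

\begin{thm}\label{thm: main with boundary}
Let $\Gamma\subset[0,1]\cap\Qq$ be a finite set which contains $0$, $1$, and every sum of its elements that is at most $1$. Then Theorem \ref{thm: main} holds with $\lct(d,\Gamma)$ and $\lct(r,\Gamma)$ in place of $\lct(d)$ and $\lct(r)$.
\end{thm}
\begin{proof}
We choose $\epsilon<1-c$ small enough for Theorems \ref{thm: periodic} and \ref{thm: reduction}. By the ACC, we may also assume that $\Lambda\subset(0,\epsilon)$. Statements (1), (2), and (4) remain true when $N$ is replaced by a multiple, so we may prove them separately.

Since $c\in\lct(d-r,\Gamma)$, Lemma \ref{lem: sum} gives $\lct(r,\Gamma)\cap(0,\epsilon)\subset\Lambda$. Theorem \ref{thm: reduction} and Lemma \ref{lem: model to L} give $\Lambda\subset\LL(r,N)$. This proves (1), and (2) is Theorem \ref{thm: periodic}.

Suppose that $r=2$. The lower bound in (4) follows from (1). By Theorem \ref{thm: reduction} and \eqref{eq: L1}, each $\delta\in\Lambda$ either has bounded numerator or has an $N$-model of dimension one. So the upper bound follows from Lemma \ref{lem: curve}.

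Suppose that $r=1$, and let $N$ satisfy (1) and (2). By \eqref{eq: L1}, the set $\{\frac1\delta\mid\delta\in\Lambda\}$ is contained in $\frac1{N!}\Nn^+$, so it meets only finitely many classes modulo $N\Zz$. Let $a_1,\dots,a_m$ be its smallest elements in these classes. By (2), the set is the union of the progressions $\{a_i+nN\mid n\geq0\}$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take $\Gamma=\{0,1\}$ in Theorem \ref{thm: main with boundary}.
\end{proof}

\end{document}
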